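\documentclass[11pt,oneside]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\matH}{\mathbb{H}}
\newcommand{\matR}{\mathbb{R}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\dimo}{\noindent\emph{Proof:} }
\newcommand{\finedimo}{{\hfill\hbox{$\square$}\vspace{4pt}}}

\title{Rigidity of hyperbolic manifolds\\ with almost geodesic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ and $N$ be compact hyperbolic $n$-manifolds with boundary, $n\geqslant 4$. Suppose that $\partial M$ is totally geodesic and that the principal curvatures of $\partial N$ are smaller than a constant depending only on $n$ and on the width of a collar of $\partial N$. We show that every isomorphism $\pi_1(M)\to\pi_1(N)$ is induced by an isometry of the complete extensions. More generally, if hyperbolic manifolds with almost geodesic boundary are glued along almost isometries, the result is homotopy equivalent to a hyperbolic manifold only when the pieces fit exactly. Both statements fail for $n=3$. The main tool is a volume-independent inequality which bounds the deviation of a pinched metric from constant curvature by its deviation from being Einstein.

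\vspace{4pt}
\noindent MSC (2020): 53C24 (primary), 30F40, 53E20 (secondary).
\end{abstract}

\noindent
Let $M$ be a compact hyperbolic $n$-manifold with non-empty totally geodesic boundary, $n\geqslant 4$. Frigerio~\cite{Fri} proved that $M$ is determined by its fundamental group among hyperbolic manifolds whose boundary is also totally geodesic. Kerckhoff and Storm~\cite{KS} proved that the holonomy of $M$ has no small deformations, even if the boundary is allowed to bend. They asked whether a global theorem of Mostow type holds as well. The difficulty is that the boundary groups are often flexible in $\matH^n$, and a manifold with bent boundary has no smooth hyperbolic double.

We prove global rigidity among all manifolds with \emph{almost} geodesic boundary and a collar of definite width. The two holonomies are not assumed to be close, and the admissible bound on the curvature of the boundary does not depend on $M$. We do not settle the question of~\cite{KS} in full, since we say nothing about strongly curved boundaries, and our bound depends on the collar.

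The argument has two parts. In the closed case, we apply the barycentre method of Besson, Courtois and Gallot~\cite{BCG} in both directions between a pinched manifold and a hyperbolic one. The Weyl curvature contributes to the two volume inequalities with opposite signs, and this cancellation gives the estimate announced in the abstract. We then smooth a glued manifold and run the Ricci flow for a long finite time. By the estimate, the resulting metric is much closer to constant curvature than the initial one. A Weitzenb\"ock formula shows that this is impossible unless the gluing was exact.

\section{Definitions and statements}

Throughout the paper $n\geqslant 4$ and $m=n-1$.

\paragraph{Almost geodesic boundary}
We will work with the following class.

\begin{defn}
Let $0<\varepsilon<1$ and $\tau>0$. An \emph{$(\varepsilon,\tau)$-manifold} is a compact connected $n$-manifold $N$ of constant curvature $-1$, with non-empty smooth boundary, such that the principal curvatures of $\partial N$ lie in $[-\varepsilon,\varepsilon]$ and the normal exponential map embeds $\partial N\times[0,\tau]$ in $N$.
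\end{defn}

Near a hypersurface $S$ with first and second fundamental forms $\sigma$ and $B$, a hyperbolic metric is written in normal coordinates as $dt^2+\sigma_t$, where
\begin{equation}\label{fermi}
\sigma_t=\cosh^2\!t\;\sigma+\sinh(2t)\,B+\sinh^2\!t\;B^2 .
\end{equation}
If $S$ is closed and has principal curvatures in $(-1,1)$, this is a complete metric on $S\times\matR$, whose levels are convex for large $|t|$. Hence $S$ is $\pi_1$-injective, and the normal exponential map of each of its lifts is a diffeomorphism onto $\matH^n$ (see~\cite{Eps}). Attaching $\partial N\times[0,\infty)$ to an $(\varepsilon,\tau)$-manifold $N$ therefore gives a complete convex cocompact manifold $\widehat N=\matH^n/\Gamma$. The components of the domain of discontinuity of $\Gamma$ correspond to the lifts of the components of $\partial N$, and their stabilizers are the \emph{peripheral} subgroups.

An isomorphism $\pi_1(N_1)\to\pi_1(N_2)$ is \emph{geometric} if it is induced by an isometry $\widehat N_1\to\widehat N_2$. We say that $N$ has \emph{Fuchsian ends} if $\widehat N=\widehat M$ for a compact $n$-manifold $M$ with totally geodesic boundary.

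\paragraph{Main results}
For every $n\geqslant4$ and $\tau>0$ there exists $\varepsilon=\varepsilon(n,\tau)>0$ for which the next four statements hold.

\begin{teo}\label{main:teo}
Let $M$ be a compact connected hyperbolic $n$-manifold with non-empty totally geodesic boundary, and let $N$ be an $(\varepsilon,\tau)$-manifold. Then every isomorphism $\pi_1(M)\to\pi_1(N)$ is geometric.
\end{teo}

\begin{teo}\label{glue:teo}
Let $Y$ be a closed connected manifold obtained from finitely many $(\varepsilon,\tau)$-manifolds $N_i$ by gluing their boundary components in pairs along $(1+\varepsilon)$-bilipschitz homeomorphisms. Suppose that $Y$ is homotopy equivalent to a closed hyperbolic manifold $Y_0$.

Then, after an isotopy of each $\partial N_i$ in $\widehat N_i$ and a homotopy of the gluing maps, the metrics of the pieces fit together into a smooth hyperbolic metric. In particular, $\pi_1(N_i)\to\pi_1(Y_0)<\mathrm{Iso}(\matH^n)$ is conjugate to the holonomy of $N_i$.
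\end{teo}

The first corollary shows that an almost geodesic boundary cannot be made geodesic by changing the hyperbolic structure, even coarsely. Recall that a \emph{Schottky set} is the complement of at least three disjoint open round balls in a sphere.

\begin{cor}\label{equiv:cor}
For an $(\varepsilon,\tau)$-manifold $N$ the following are equivalent:
\begin{enumerate}
\item $N$ has Fuchsian ends;
\item the double of $N$ is homotopy equivalent to a closed hyperbolic manifold;
\item $\pi_1(N)$ is quasi-isometric to the fundamental group of a compact hyperbolic $n$-manifold with non-empty totally geodesic boundary;
\item the limit set of $\widehat N$ is quasisymmetric to a Schottky set of measure zero in $S^{n-1}$.
\end{enumerate}
\end{cor}

\begin{cor}\label{qc:cor}
There exists $K=K(n,\tau)>1$ with the following property. Suppose that a closed hyperbolic $n$-manifold is cut along a two-sided hypersurface into $(\varepsilon/2,2\tau)$-manifolds. Then every $K$-quasiconformal deformation of the holonomy of any of the pieces is trivial.
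\end{cor}

By doubling, Corollary~\ref{qc:cor} applies to every compact manifold with totally geodesic boundary and a collar of width $2\tau$. It also applies to manifolds without Fuchsian ends, which we construct in Proposition~\ref{ex:prop}.

\paragraph{Almost hyperbolic metrics}
For a metric $g$ in dimension $d$, let $R=R(g)$ be the curvature tensor minus the algebraic tensor of constant curvature $-1$. Its contraction is $E=E(g)=\Ric+(d-1)g$. We call $g$ \emph{$\delta$-hyperbolic} if $|\nabla^jR|\leqslant\delta$ for $0\leqslant j\leqslant 2d$. We write $\|\cdot\|_j$ for the Sobolev norm of order $j$, so $\|\cdot\|_0$ is the $L^2$-norm.

\begin{teo}\label{stab:teo}
There exist $\delta,C>0$, depending only on $n$, such that every $\delta$-hyperbolic metric on a closed $n$-manifold which is homotopy equivalent to a closed hyperbolic manifold satisfies
$$\|R\|_n\leqslant C\,\|E\|_n .$$
\end{teo}

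Gromov and Thurston~\cite{GT} showed that arbitrarily pinched manifolds need not be hyperbolic, and Corollary~\ref{equiv:cor} decides exactly when this happens for a double. Theorem~\ref{glue:teo} says that the hybrid construction of~\cite{GPS} has no approximate version of the above kind. The topological hypothesis in Theorem~\ref{stab:teo} is necessary, because of the pinched Einstein metrics of Fine--Premoselli~\cite{FP} and Hamenst\"adt--J\"ackel~\cite{HJ}. For $n=4$ and $E=0$ the theorem is contained in~\cite{BCG}, where the Gauss--Bonnet formula is used.

\paragraph{Analytic conventions}
We never need a bound on the injectivity radius. Sobolev, trace, interpolation and elliptic estimates are applied on balls of fixed radius in the universal covering, and then integrated over the centre by means of
\begin{equation}\label{fubini}
\int_Y\Big(\int_{B(\tilde x,r)}f\Big)dx=\int_Y f(x)\,\vol B(\tilde x,r)\,dx .
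\end{equation}
For a tensor $T$ we set $|T|_1=|T|+|\nabla T|$, and we let $T^\sharp(x)$ be the supremum of $|T|_1$ on $B(\tilde x,1)$. On a closed $\delta$-hyperbolic $n$-manifold we thus have $\|T^\sharp\|_0\leqslant C\|T\|_n$. The symbol $*$ denotes a linear combination of contractions, and $\Delta=-\nabla^*\nabla$.

For a symmetric $2$-tensor $h$ in dimension $d$, put $Ph=-\Delta h-2h+2(\tr h)g$. We will use the standard formulas
\begin{align}
\nabla^i\nabla_jh_{ik}&=\nabla_j(\dv h)_k-d\,h_{jk}+(\tr h)g_{jk}+(R*h)_{jk},\label{comm}\\
E'(h)&=\tfrac12Ph+\mathrm{sym}\nabla\big(\dv h-\tfrac12\nabla\tr h\big)+R*h,\label{lin}
\end{align}
where $E'$ is the linearization of $E$. For traceless $h$, integrate $|\nabla_ih_{jk}-\nabla_jh_{ik}|^2\geqslant0$ and use~\eqref{comm}. Since also $P(fg)=(-\Delta f+2(d-1)f)g$, we obtain Koiso's inequality~\cite{Koi} on closed $\delta$-hyperbolic manifolds:
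\begin{equation}\label{koiso}
\int\langle Ph,h\rangle\geqslant(d-2-C\delta)\int|h|^2 .
\end{equation}

\section{Some lemmas on horospheres}

In this section and the next, $(Y,g)$ is a closed $\delta$-hyperbolic $n$-manifold with universal covering $X$. The positive constants $c,C$ depend only on $n$, and $\delta$ is small in terms of $n$.

Let $S_x$ be the unit sphere of $T_xX$, with its round probability measure $dv$. For $v\in S_x$ let $\gamma_v$ be the ray with initial vector $v$. Let $A(v)$ be the Hessian at $x$ of the Busemann function of $\gamma_v(\infty)$, and write
$$A(v)=I-v\otimes v+U(v),\qquad u(v)=\tr U(v).$$
By Hessian comparison, $|U|\leqslant C\delta$ and $A(v)\geqslant(1-C\delta)(I-v\otimes v)$. We also use the standard fact, obtained by differentiating the Riccati equation, that Busemann functions have uniformly bounded derivatives of orders $1$ to $4$.

Errors will be measured by
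$$e(v)=\int_0^\infty e^{-r/2}\,(E^\sharp+\delta R^\sharp)(\gamma_v(r))\,dr,\qquad \bar e(x)^2=\int_{S_x}e(v)^2\,dv .$$
We have $e\leqslant C\delta$, and the invariance of the Liouville measure gives
\begin{equation}\label{ebar}
\|\bar e\|_0\leqslant C\big(\|E\|_n+\delta\|R\|_n\big).
\end{equation}
We denote by $\bar U(x)$ and $\bar u(x)$ the means of $U$ and $u$ over $S_x$.

Along a geodesic $\gamma$ let $\calR=R(\cdot,\gamma')\gamma'$, so that $\tr\calR=E(\gamma',\gamma')$. We identify tensors along $\gamma$ with tensors at $\gamma(0)$ by parallel transport. If $\gamma$ is varied with $\gamma(0)$ fixed and with Jacobi field $J$, the variation $\dot\calR$ satisfies
\begin{equation}\label{var}
|\dot\calR|\leqslant C\ell\,|R|_1,\qquad|\tr\dot\calR|\leqslant C\ell\,|E|_1,
\end{equation}
where $\ell(r)=|J'(0)|+|J(r)|+\int_0^r|J|$. The three summands account for the variation of the direction, of the position and of the parallel transport.

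\begin{lemma}\label{horo:lem}
Let $v,v'\in S_x$ and $s=|v-v'|$. Then $|u(v)|\leqslant Ce(v)$ and
$$|U(v')-U(v)|\leqslant C\delta s,\qquad|u(v')-u(v)|\leqslant C\big(s\,e(v)+\delta s^2\big).$$
\end{lemma}
\dimo
Along $\gamma_v$ the tensor $U(r)=U(\gamma_v'(r))$ solves $U'=2U+U^2+\calR$. For $T<\infty$ let $U_T$ be the solution on $[0,T]$ with $U_T(T)=0$, and put $U_\infty=U$. These solutions are bounded by $C\delta$. Integrating backwards we get
\begin{equation}\label{Ubound}
|U_T(r)|\leqslant C\int_r^Te^{-7(r'-r)/4}\,|R|(\gamma_v(r'))\,dr' .
\end{equation}
Taking traces in the equation gives $u(v)=-\int_0^\infty e^{-2r}(|U|^2+\tr\calR)\,dr$. Since $|U|^2\leqslant C\delta|U|$, this proves $|u(v)|\leqslant Ce(v)$.

Let $T<\infty$. The difference $W=U-U_T$ solves $W'=2W+UW+WU_T$ and $|W(T)|\leqslant C\delta$. So by~\eqref{Ubound}
\begin{equation}\label{tail}
|U(0)-U_T(0)|\leqslant C\delta\exp\Big(-2T+C\int_0^T|R|(\gamma_v(r))\,dr\Big).
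\end{equation}
Now vary $v$ with unit speed. The Jacobi equation gives $|J(r)|\leqslant\exp(r+C_0\int_0^r|R|)$ for some $C_0=C_0(n)$, hence $\ell(r)\leqslant Ce^{9r/8}$. The variation $V$ of $U_T$ solves $V'=2V+U_TV+VU_T+\dot\calR$ with $V(T)=0$. Therefore
$$|V(r)|\leqslant C\int_r^Te^{-7(r'-r)/4}\,e^{9r'/8}\,|R|_1\,dr' .$$
In particular $|V(0)|\leqslant C\delta$, and letting $T\to\infty$ proves the bound on $U(v')-U(v)$. Moreover $\tr V(0)=-\int_0^Te^{-2r}(2\langle U_T,V\rangle+\tr\dot\calR)\,dr$, so
\begin{equation}\label{trV}
|\tr V(0)|\leqslant C\int_0^Te^{-r/2}\,(|E|_1+\delta|R|_1)(\gamma_v(r))\,dr .
\end{equation}

The last inequality of the statement is trivial if $s=0$ or $s\geqslant1/2$. Otherwise put $\varrho(T)=\int_0^TR^\sharp(\gamma_v(r))\,dr$, and choose $T$ so that $s\exp(T+C_0\varrho(T))=1/2$. Consider the rays whose initial vectors lie on the short arc from $v$ to $v'$. As long as they stay within distance $1$ of $\gamma_v$ and $r\leqslant T$, the bound on $J$ shows that they stay within distance $\pi/4$. Hence they do so on all of $[0,T]$. Integrating~\eqref{trV} over the arc and using~\eqref{tail} at its ends, we find
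$$|u(v')-u(v)|\leqslant Cs\,e(v)+C\delta\,e^{-2T+C\varrho(T)} .$$
If $\varrho(T)\leqslant1$, the last term is at most $C\delta s^2$. If $\varrho(T)>1$, then $e(v)\geqslant\delta e^{-T/2}$. As $\varrho(T)\leqslant2\delta T$, we also have $2s\geqslant e^{-9T/8}$, and the last term is at most $C\delta e^{-7T/4}\leqslant Cs\,e(v)$.
\finedimo

For $z=\gamma_v(t)$ with $v\in S_x$, write the volume element at $z$ as $\theta(x,z)\,dt\,dv$. The density $\theta$ is symmetric in $x$ and $z$ (see~\cite[Chapter~6]{Bes}). Let $A_t(v)$ be the Hessian at $x$ of the distance from $z$. The Riccati equation gives $|A_t(v)-A(v)|\leqslant Ce^{-t}$ for $t\geqslant1$.

\begin{lemma}\label{theta:lem}
For $t\geqslant1$ we have $-\nabla_x\log\theta(x,z)=(\tr A_t(v))\,v+\zeta$, where $\zeta\perp v$ and $|\zeta|\leqslant Ce(v)$.
\end{lemma}
\dimo
Use polar coordinates at $z$. The radial derivative of $\log\theta$ is the mean curvature of the sphere, which gives the first term.

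Parametrize the segment from $z$ to $x$ by $r\in[0,t]$. On its normal bundle write the Hessian of the distance from $z$ as $\coth r\,I+Q(r)$. Then $Q(0)=0$, $|Q|\leqslant C\delta$, and
$$Q'+2\coth r\;Q+Q^2+\calR=0,\qquad\log\theta=\mathrm{const}+m\log\sinh t+\int_0^t\tr Q .$$
Move $x$ with unit speed on the sphere centred at $z$. By Jacobi field comparison $\ell(r)\leqslant Ce^{-7(t-r)/8}$. Since $\coth\geqslant1$, the differentiated equation and~\eqref{var} give
$$\int_0^t|\dot Q|\leqslant C\int_0^t\ell\,|R|_1,\qquad\int_0^t|\tr\dot Q|\leqslant C\int_0^t\big(\ell\,|E|_1+\delta|\dot Q|\big).$$
So the derivative of $\log\theta$ is at most $Ce(v)$ in absolute value.
\finedimo

Fix a smooth function $\chi$ supported in $(1,2)$ with $\int\chi^2=1$. For $L\geqslant1$ put $\rho_L(t)=\chi(t/L)^2/L$ and
$$k_L(x,z)=\frac{\rho_L(d(x,z))}{\theta(x,z)},\qquad Z_L=\nabla_x\log k_L .$$
Thus $k_L(x,z)\,dz=\rho_L(t)\,dt\,dv$ is a probability measure.

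\begin{lemma}\label{fisher:lem}
Uniformly in $x$, as $L\to\infty$ we have
$$\int|Z_L|^2k_L\,dz\leqslant(m+\bar u(x))^2+C\bar e(x)^2+o(1).$$
Moreover $|\bar U(x)|\leqslant C\bar e(x)$.
\end{lemma}
\dimo
Since $\int(\rho_L')^2/\rho_L=O(L^{-2})$, Lemma~\ref{theta:lem} gives $Z_L=(m+u(v))v+\zeta+o(1)$ in $L^2(k_L\,dz)$. The first claim follows, because $\zeta\perp v$ and both $|\zeta|$ and $|u|$ are at most $Ce$.

For every $x$ we have $\int\nabla_xd(x,z)\,k_L\,dz=-\int v\,dv=0$. Differentiating in $x$ gives $\int A_t\,k_L\,dz=\int v\otimes Z_L\,k_L\,dz$. As $L\to\infty$ the left side tends to $\frac mnI+\bar U(x)$, while the right side is within $C\bar e(x)+o(1)$ of $\frac mnI$.
\finedimo

\section{The closed case}

We now prove Theorem~\ref{stab:teo}, so we suppose that $Y$ is homotopy equivalent to a closed hyperbolic manifold $Y_0$. Put $\omega=(1+\bar u/m)^n$. The function $\bar u$ contains a term of the order of $|R|^2$, which is too large to be treated as an error. We will therefore compare $\vol(Y_0)$ from both sides with $\int_Y\omega$ instead of $\vol(Y)$.

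We need two algebraic facts. First, vector-valued functions $\xi,Z$ satisfy
\begin{equation}\label{CS}
\Big(\det\int\xi\otimes Z\Big)^2\leqslant\det\int\xi\otimes\xi\;\cdot\;\det\int Z\otimes Z .
\end{equation}
Second, by~\cite[Appendix~B]{BCG}, a symmetric matrix $H$ with $0\leqslant H<I$ and $\tr H=1$ satisfies
\begin{equation}\label{alg}
\Psi(H):=\frac{m^n}{n^{n/2}}\,\frac{\sqrt{\det H}}{\det(I-H)}\leqslant1-c\,|H-I/n|^2 .
\end{equation}
By monotonicity, $\Psi(H)\leqslant1$ also when $\tr H<1$.

\begin{prop}\label{upper:prop}
We have $\vol(Y_0)\leqslant\int_Y(\omega+C\bar e^2)$.
\end{prop}
\dimo
Let $f_0:X\to\matH^n$ lift a homotopy equivalence. The function $\log\cosh d(\cdot,p)$ on $\matH^n$ is smooth and proper. If $-\xi$ is its gradient, then $|\xi|<1$ and its Hessian is $I-\xi\otimes\xi$. So we can define a smooth equivariant map $f:X\to\matH^n$ by letting $f(x)$ be the minimum point of
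$$y\longmapsto\int\log\cosh d(y,f_0(z))\;k_L(x,z)\,dz .$$
Differentiating the equation $\int\xi\,k_L=0$ gives $(I-H)\,df=\int\xi\otimes Z_L\,k_L$, where $H=\int\xi\otimes\xi\,k_L$. By~\eqref{CS}, the bound $\Psi\leqslant1$ and the inequality of arithmetic and geometric means,
$$|\Jac f|\leqslant\Big(m^{-2}\int|Z_L|^2k_L\Big)^{n/2}.$$
The induced map $Y\to Y_0$ is a homotopy equivalence, hence onto. We integrate, apply Lemma~\ref{fisher:lem} and let $L\to\infty$.
\finedimo

In the other direction we use the natural map of~\cite{BCG,BCG2}. Let $F:\partial\matH^n\to\partial X$ be the equivariant homeomorphism. For $x\in\matH^n$, push the visual measure of $x$ forward by $F$, and let $\phi(x)\in X$ be the unique minimum point of the corresponding mean of Busemann functions. The map $\phi$ is equivariant and of class $C^3$.

Put $y=\phi(x)$. Then $F$ induces a map $F_x:S_x\to S_y$ with $\int F_x\,dv=0$, and differentiating this equation gives
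\begin{equation}\label{dphi}
(I-H+G)\,d\phi=m\,\Theta,
\end{equation}
where
$$H=\int F_xv\otimes F_xv\,dv,\qquad G=\int U(F_xv)\,dv,\qquad\Theta=\int F_xv\otimes v\,dv .$$
We measure the distortion of $F$ at $x$ by
$$D(x)^2=\min_O\int|F_xv-Ov|^2\,dv=2-2\tr\sqrt{\Theta^*\Theta},$$
where $O$ ranges over the linear isometries $T_x\matH^n\to T_yX$.

\begin{prop}\label{lower:prop}
We have $\int_Y(\omega-C\bar e^2)\leqslant\vol(Y_0)-c\int_{Y_0}D^2$. Moreover $|\Jac\phi|\leqslant2$.
\end{prop}
\dimo
Put $J_0=m^n|\det\Theta|/\det(I-H)$. By~\eqref{CS} we can write $|\det\Theta|=\kappa\,n^{-n/2}\sqrt{\det H}$ with $\kappa\in[0,1]$, and then $J_0=\kappa\Psi(H)$. By~\eqref{alg}, both $1-\kappa$ and $c|H-I/n|^2$ are at most $1-J_0$. Since $\tr H=1$, we also have
$$\tr\sqrt{\Theta^*\Theta}\geqslant n|\det\Theta|^{1/n}\geqslant\kappa\det(nH)\geqslant\kappa\big(1-C|H-I/n|^2\big).$$
It follows that $J_0\leqslant1-cD^2$.

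We claim that, with new constants,
\begin{equation}\label{point}
\omega(y)\,|\Jac\phi(x)|\leqslant\exp\big(-cD(x)^2+C\bar e(y)^2\big).
\end{equation}
Fix a small $\lambda=\lambda(n)>0$. Hessian comparison gives $\omega|\Jac\phi|\leqslant(1+C\delta)J_0$. This proves~\eqref{point} when $D\geqslant\lambda$, since $\delta$ is small.

Suppose that $D<\lambda$, and let $O$ realize the minimum. Then $|H-I/n|\leqslant2D$ and $|\Theta-O/n|\leqslant D$. We apply Lemma~\ref{horo:lem} to the vectors $Ov$ and $F_xv$ and integrate. As $Ov$ is uniformly distributed on $S_y$, this and Lemma~\ref{fisher:lem} give
\begin{equation}\label{G}
|G|\leqslant C(\bar e+\delta D),\qquad|\tr G-\bar u|\leqslant C(D\bar e+\delta D^2),
\end{equation}
where $\bar e$ and $\bar u$ are evaluated at $y$. Since $(I-H)^{-1}=\frac nmI+O(D)$, Taylor's formula yields
$$\log\det(I-H+G)\geqslant\log\det(I-H)+\tfrac nm\bar u-C(D\bar e+\delta D^2+\bar e^2).$$
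On the other hand $\log\omega\leqslant\frac nm\bar u$. The terms in $\bar u$ cancel, and~\eqref{dphi} gives
$$\log(\omega|\Jac\phi|)\leqslant-cD^2+C(D\bar e+\delta D^2+\bar e^2).$$
Young's inequality now proves~\eqref{point}.

Put $\omega'=\omega\exp(-C\bar e^2)$, with $C$ as in~\eqref{point}. Then $\omega'\geqslant1/2$, so $|\Jac\phi|\leqslant2$. The induced map $Y_0\to Y$ is onto, so by the area formula
$$\int_Y\omega'\leqslant\int_{Y_0}(\omega'\circ\phi)\,|\Jac\phi|\leqslant\int_{Y_0}e^{-cD^2}.$$
Since $D^2\leqslant2$, the statement follows.
\finedimo

Adding the two propositions we obtain
\begin{equation}\label{Dbound}
\int_{Y_0}D^2\leqslant C\int_Y\bar e^2 .
\end{equation}
It remains to show that $D$ controls the curvature.

\begin{lemma}\label{curv:lem}
For every sufficiently small $r>0$ there exists $C_r=C_r(n)$ such that, whenever $y=\phi(x)$,
$$|R(y)|^2\leqslant C_r\Big(D(x)^2+\int_{B(x,1)}D^2+\int_{B(y,1)}\bar e^2\Big)+Cr^2R^\sharp(y)^2 .$$
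\end{lemma}
\dimo
We may assume $D(x)<\lambda$, for otherwise the first term suffices. The equation defining $\phi$ has uniformly bounded derivatives up to order $3$, and its derivative in $y$ is $I-H+G\geqslant I/2$. By~\eqref{dphi} and~\eqref{G}, $d\phi(x)$ is within $C(D(x)+\bar e(y))$ of an isometry. So the implicit function theorem gives $r_0=r_0(n)<1/2$ such that, on $B=B(x,r_0)$, the map $\phi$ is $2$-bilipschitz and has uniformly bounded derivatives up to order $3$.

Let $\eta=\phi^*g-g_{\matH^n}$. Then $\eta$ is bounded in $C^2(B)$, and $|\eta|\leqslant C(D+\bar e\circ\phi)$ on $B$. Indeed, we have just seen this where $D<\lambda$, and it is trivial elsewhere.

The covariant tensor $\phi^*R$ equals a linear expression in $\nabla^2\eta$ with constant coefficients, plus $O(|\eta|+|\nabla\eta|^2)$. An integration by parts against a cut-off function gives
$$\int_{B(x,r_0/2)}|\nabla\eta|^2\leqslant C\int_B|\eta|\big(|\nabla\eta|+|\nabla^2\eta|\big)\leqslant C\int_B|\eta| .$$
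For $r<r_0/2$, average the components of $\phi^*R$ in normal coordinates against a bump function of mass one supported in $B(x,r)$. After two integrations by parts, the average is at most $C_r\int_B|\eta|$. It differs from $(\phi^*R)(x)$ by at most $CrR^\sharp(y)$. The Cauchy--Schwarz inequality finishes the proof.
\finedimo

We integrate this inequality over $y\in Y$, choosing for each $y$ the preimage $x$ which minimizes the right side. Using $|\Jac\phi|\leqslant2$, together with~\eqref{fubini}, \eqref{Dbound} and~\eqref{ebar}, we get
$$\|R\|_0\leqslant C_r\big(\|E\|_n+\delta\|R\|_n\big)+Cr\|R\|_n .$$
The second Bianchi identity expresses $\Delta R$ as a linear combination of $\nabla^2E$, $R$ and $R*R$. Hence $\|R\|_n\leqslant C(\|R\|_0+\|E\|_n)$. Choosing first $r$ and then $\delta$ small, we absorb the terms in $\|R\|_n$, and Theorem~\ref{stab:teo} is proved.

\section{The case of a gluing}

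This section proves Theorem~\ref{glue:teo}. Its last assertion follows from the first one by Mostow's theorem. Fix $n$ and $\tau\leqslant1$, and suppose that the first assertion fails for a sequence of gluings with $\varepsilon\to0$. We omit the index of the sequence. A tensor is said to be $o(1)$ if it tends to zero in $C^j$ for every $j$.

\begin{lemma}\label{normal:lem}
After an isotopy of the boundaries and a homotopy of the gluing maps, we may assume the following. The pieces have minimal boundary with a collar of width $\tau/2$, and the gluing maps are diffeomorphisms. Let $S\subset Y$ be the cooriented hypersurface along which they are glued, and let $\sigma^\pm,B^\pm$ be the fundamental forms induced on $S$ from its two sides. Then $B^\pm$ and $a=\sigma^+-\sigma^-$ are $o(1)$, and $\dv a=\frac12\nabla\tr a$ with respect to $\sigma^+$.
\end{lemma}
\dimo
Let $t$ be the signed distance in $\matH^n$ from a lift of a boundary component. By~\eqref{fermi}, where $|t|\leqslant3$ the Hessian of $\sinh t$ is $(\sinh t)\,g+O(\varepsilon)$. So on balls of radius $2$ centred on the lift, $\sinh t$ is within $O(\varepsilon)$ in $C^2$ of a linear form on the hyperboloid.

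Convolve $\sinh t$ with a fixed radial bump function. The zero set is an equivariant hypersurface, $C^1$-close to the original one, whose second fundamental form is $o(1)$. Its Jacobi operator $\Delta-m+o(1)$ is uniformly invertible on H\"older spaces, by the maximum principle and Schauder's estimates. The implicit function theorem gives a minimal graph over it, of size $o(1)$. Distinct lifts of the new boundaries are still at distance at least $2\tau-o(1)$, so the collars persist.

The gluing maps are now $(1+o(1))$-bilipschitz. By the Arzel\`a--Ascoli theorem, in normal coordinates on balls of fixed radius they are uniformly close to isometries of $\matH^m$. Their centre of mass mollifications are then $C^\infty$-close to isometries on such balls. Being local diffeomorphisms and homotopy equivalences, they are diffeomorphisms, and $a=o(1)$.

Finally we replace $\sigma^-$ by $(\exp\xi)^*\sigma^-$ for a vector field $\xi$. Up to $o(1)$, the linearization in $\xi$ of the last condition is the operator $\Delta+\Ric$. It is uniformly invertible for the same reason as above, so there is a solution $\xi=o(1)$.
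\finedimo

Put $b=B^+-B^-$ and $\mu=\|b\|_0$. We say that a tensor $T$ is $O(\mu)$, respectively $o(\mu)$, if for every $j$ we have $\|T\|_j=O(\mu)$, respectively $\|T\|_j=o(\mu)$. The product of an $o(1)$ and an $O(\mu)$ is $o(\mu)$. By interpolation, if $T=O(\mu)$ and $\|T\|_0=o(\mu)$, then $T=o(\mu)$. Thanks to the collars, this also holds on $Y$ cut along $S$, and both notions are preserved by restriction to either side of $S$.

\begin{lemma}\label{ab:lem}
We have $b=O(\mu)$. On $(S,\sigma^+)$, the tensors $a$, $\tr b$, $\dv b$ and $Pb-(m-2)b$ are $o(\mu)$.
\end{lemma}
\dimo
Let $\mathcal E$ stand for any linear expression in $b,a,\nabla a,\nabla^2a$ with $o(1)$ coefficients. The Gauss equation shows that $R(\sigma^\pm)=o(1)$ and $E(\sigma^\pm)=-(B^\pm)^2$. Subtracting, and using~\eqref{lin} and the gauge condition, we get $Pa=\mathcal E$.

Each $B^\pm$ is a traceless Codazzi tensor for $\sigma^\pm$. So $\tr b$, $\nabla_ib_{jk}-\nabla_jb_{ik}$ and $\dv b$ are linear in $a$ and $\nabla a$ with $o(1)$ coefficients. By~\eqref{comm} it follows that $-\Delta b=mb+\mathcal E$.

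As $m\geqslant3$, the operator $P$ is coercive by~\eqref{koiso}. For $j\geqslant2$ the elliptic estimates therefore give
$$\|a\|_j\leqslant o(1)\big(\|a\|_j+\|b\|_j\big),\qquad\|b\|_j\leqslant C_j\mu+o(1)\big(\|a\|_j+\|b\|_j\big).$$
All the claims follow.
\finedimo

Far enough in the sequence, $\mu=0$ would imply $a=b=0$, and by~\eqref{fermi} the pieces would fit smoothly. So we may assume $\mu>0$.

We give $Y$ the smooth structure defined by normal coordinates on the collar $S\times[-\tau/2,\tau/2]$. Let $g$ be the hyperbolic metric of $Y\setminus S$. On the two halves of the collar it equals $dt^2+\sigma^\pm_t$, and by~\eqref{fermi} both expressions make sense for all $t$. Fix a smooth function $\beta(t)$ with values in $[0,1]$, equal to $0$ for $t\leqslant-\tau/4$ and to $1$ for $t\geqslant\tau/4$. Let $g_0$ be the smooth metric which equals $g$ off the collar and $dt^2+\beta\sigma_t^++(1-\beta)\sigma_t^-$ on it. Then on $Y\setminus S$
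\begin{equation}\label{h0}
h_0:=g_0-g=(\beta(t)-\mathbf 1_{t>0})\sinh(2t)\,b+o(\mu).
\end{equation}
So $h_0$ and $R(g_0)$ are both $o(1)$ and $O(\mu)$. On the collar $g_0$ differs by $o(1)$ from the warped product $dt^2+\cosh^2\!t\,\sigma^+$. Computing in that metric, Lemma~\ref{ab:lem} shows that $\tr h_0$ and $\dv h_0$ are $o(\mu)$.

\begin{lemma}\label{flow:lem}
There are smooth metrics $\hat g$ on $Y$ with $R(\hat g)=o(\mu)$, such that $\hat g-g_0$ is both $o(1)$ and $O(\mu)$, and its trace and divergence are $o(\mu)$.
\end{lemma}
\dimo
Let $g_s$ be the normalized Ricci flow $\partial_sg_s=-2E(g_s)$ starting at $g_0$. The tensor $(\partial_s-\Delta)R$ is a linear combination of $R$ and $R*R$. Apply the maximum principle to $R$ and its derivatives. For each fixed $T$, the flow eventually exists on $[0,T]$, and $R(g_s)$ and $g_s-g_0$ are $o(1)$ uniformly on this interval. By a diagonal argument the same holds for a sequence of times $T\to\infty$. We put $\hat g=g_T$.

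The following energy estimate is classical, see~\cite{Ye}. We have $\partial_sE=-PE+R*E$. As $n-2\geqslant2$, inequality~\eqref{koiso} gives $\|E(g_s)\|_0\leqslant Ce^{-s}\mu$. Moreover
$$\partial_s\|\nabla^jE\|_0^2\leqslant-2\|\nabla^{j+1}E\|_0^2+C_j\|E\|_j^2\leqslant-4\|\nabla^jE\|_0^2+C_j'\|E\|_0^2,$$
by interpolation. Hence $\|E(g_s)\|_j\leqslant C_je^{-s}\mu$ for every $j$. It follows that $\hat g-g_0$ and $R(\hat g)$ are $O(\mu)$, and that $E(\hat g)=o(\mu)$. Since $Y$ is homotopy equivalent to $Y_0$, Theorem~\ref{stab:teo} applies to $\hat g$ and gives $R(\hat g)=o(\mu)$.

The function $q=\tr E$ satisfies $\partial_sq=\Delta q-2mq+2|E|^2$. At time zero, linearizing the scalar curvature at $g$ gives
$$q=\dv\dv h_0-\Delta\tr h_0+m\tr h_0+o(\mu)=o(\mu).$$
The energy inequality and interpolation show that $e^sq=o(\mu)$ uniformly on $[0,T]$. By the Bianchi identity $\dv E=\frac12\nabla q$. Since $\hat g-g_0=-2\int_0^TE\,ds$ and $g_s-g_0=o(1)$, the last claim follows.
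\finedimo

On $Y\setminus S$ put $h=\hat g-g$. This tensor is $o(1)$ and $O(\mu)$, and its trace and divergence are $o(\mu)$. Let $p$ be its restriction to $TS$ from the positive side. We now compute $\int_S\langle p,b\rangle$ in two ways. The idea of playing the rigidity of the boundary against a Weitzenb\"ock formula in the interior comes from~\cite{KS}.

\begin{lemma}\label{bdry:lem}
We have $\int_S\langle p,b\rangle=o(\mu^2)$.
\end{lemma}
\dimo
The metric induced on $S$ by $\hat g$ is $\sigma^++p$. The corresponding second fundamental form is $o(1)$ and differs from $B^+$ by $O(\mu)$. Since $R(\hat g)=o(\mu)$, the Gauss equation gives $E(\sigma^++p)-E(\sigma^+)=o(\mu)$. By~\eqref{lin},
$$\tfrac12Pp+\mathrm{sym}\nabla\big(\dv p-\tfrac12\nabla\tr p\big)=o(\mu)$$
on $S$. We pair this with $b$ and integrate by parts. By Lemma~\ref{ab:lem} we are left with $(m-2)\int_S\langle p,b\rangle=o(\mu^2)$, and $m-2=n-3>0$.
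\finedimo

\begin{lemma}\label{int:lem}
We have $(n-2)\int_Y|h|^2\leqslant2\int_S\langle p,b\rangle+o(\mu^2)$.
\end{lemma}
\dimo
We use the metric $g_0$ and its connection. On $Y\setminus S$ we have $E(g)=0$ and $E(g+h)=o(\mu)$, so~\eqref{lin} gives $\Delta h=-2h+o(\mu)$. Consider the vector field
$$W_i=h^{jk}(\nabla_ih_{jk}-\nabla_jh_{ik}).$$
By~\eqref{comm}, up to an error whose $L^1$-norm is $o(\mu^2)$,
$$\dv W=\tfrac12|\nabla_ih_{jk}-\nabla_jh_{ik}|^2+(n-2)|h|^2 .$$
Let $[\,\cdot\,]$ denote the jump across $S$. Since $\hat g-g_0$ is smooth, $h$ has the same jumps as $h_0$. By~\eqref{h0}, the jumps of $h$ and of its tangential derivatives are $o(\mu)$, while
\begin{equation}\label{jump}
[\nabla_th]=-2b+o(\mu).
\end{equation}
As $b$ has only tangential components, $\int_S[W_t]=-2\int_S\langle p,b\rangle+o(\mu^2)$. The divergence theorem says that $\int_{Y\setminus S}\dv W=-\int_S[W_t]$, and the lemma follows.
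\finedimo

The last two lemmas give $\|h\|_0=o(\mu)$, and hence $h=o(\mu)$ on $Y$ cut along $S$. By~\eqref{jump} we get $b=o(\mu)$. This contradicts $\|b\|_0=\mu>0$ and proves Theorem~\ref{glue:teo}.

\begin{rem}\label{double:rem}
\emph{When $Y$ is the double of $N$, we can use the same minimal boundary in both copies and glue by the identity. Then $a=0$ and $b=2B^+$. So in this case the proof shows that the minimal boundary is totally geodesic.}
\end{rem}

\section{The case of non-empty boundary}

The next lemma uses the characterization of peripheral spheres given in~\cite{Fri}, where the argument is attributed to Otal.

\begin{lemma}\label{periph:lem}
Let $M$ and $N$ be as in Theorem~\ref{main:teo}. Every isomorphism $\varphi:\pi_1(M)\to\pi_1(N)$ extends to an isomorphism between the fundamental groups of the doubles $DM$ and $DN$.
\end{lemma}
\dimo
Both groups are convex cocompact, so $\varphi$ induces an equivariant homeomorphism $\Lambda_M\to\Lambda_N$ of their limit sets. Let $\Sigma$ be the round sphere bounding a component of $S^{n-1}\setminus\Lambda_M$, and let $\Sigma'$ be its image. By~\cite[Lemma~2.1]{Fri} the non-empty set $\Lambda_M\setminus\Sigma$ is connected. So $\Lambda_N\setminus\Sigma'$ lies in exactly one of the two components of $S^{n-1}\setminus\Sigma'$. The other one is a component of $S^{n-1}\setminus\Lambda_N$, and it has the same stabilizer as $\Sigma'$.

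Thus $\varphi$ maps peripheral subgroups onto peripheral subgroups, and it induces an injection from the components of $\partial M$ to those of $\partial N$. The class of $\partial M$ vanishes in $H_{n-1}(M;\matZ/2)$, and both manifolds are aspherical. So the union of the corresponding components of $\partial N$ is null-homologous mod $2$ in $N$, and it must be all of $\partial N$. Hence $\varphi$ identifies the graphs of groups which describe the two doubles.
\finedimo

We can now prove Theorem~\ref{main:teo}. The doubles are aspherical, so by the lemma $DN$ is homotopy equivalent to the closed hyperbolic manifold $DM$. By Theorem~\ref{glue:teo}, the composition of $\varphi^{-1}$ with $\pi_1(M)<\pi_1(DM)<\mathrm{Iso}(\matH^n)$ is conjugate to the holonomy of $N$. This means that $\varphi$ is geometric.

\vspace{4pt}
\noindent\emph{Proof of Corollary~\ref{equiv:cor}:}
Lemma~\ref{periph:lem} shows that (1) implies (2), and Remark~\ref{double:rem} gives the converse. Clearly (1) implies (3). A quasi-isometry induces a quasisymmetric map of the limit sets, and the limit set of a compact manifold with non-empty geodesic boundary is a Schottky set of measure zero. So (3) implies (4).

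Suppose that (4) holds, and transport the action of $\pi_1(N)$ to the Schottky set $\Lambda$. By Bonk, Kleiner and Merenkov~\cite[Theorem~1.1]{BKM}, a quasisymmetric map between Schottky sets of measure zero is the restriction of a M\"obius transformation. So $\pi_1(N)$ acts by M\"obius transformations, properly and cocompactly on the triples of distinct points of $\Lambda$. It is therefore isomorphic to a convex cocompact group with limit set $\Lambda$. The convex core of this group has totally geodesic boundary, and Theorem~\ref{main:teo} gives (1).
\finedimo

\noindent\emph{Proof of Corollary~\ref{qc:cor}:}
Let $N$ be one of the pieces, and consider the barycentric extension~\cite{DE} of the $K$-quasiconformal map which defines the deformation. As $K\to1$, normalized $K$-quasiconformal maps subconverge to M\"obius transformations. So the extension is $C^2$-close to an isometry on every unit ball, with bounds depending only on $n$ and $K$. It is then an equivariant diffeomorphism with bilipschitz constant close to $1$, and it carries $N$ to an $(\varepsilon,\tau)$-manifold $N'$ with the deformed holonomy. We replace $N$ by $N'$ in the given decomposition and apply Theorem~\ref{glue:teo}.
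\finedimo

\paragraph{Examples without Fuchsian ends}
The equivalent conditions of Corollary~\ref{equiv:cor} do fail for some manifolds in every dimension. This is seen by a standard arithmetic construction.

\begin{prop}\label{ex:prop}
For all $n\geqslant4$, $0<\varepsilon<1$ and $\tau>0$, some closed hyperbolic $n$-manifold can be cut into $(\varepsilon,\tau)$-manifolds without Fuchsian ends.
\end{prop}
\dimo
Consider the form $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$ over $\matZ[\sqrt2]$. Choose integral spacelike vectors $\nu,\nu'$ which span a positive definite plane and make a small angle $\alpha>0$. Let $\Gamma$ be the principal congruence subgroup of large prime level $l$. It is a torsion-free cocompact lattice.

For $\gamma\in\Gamma$ and $w,w'\in\{\nu,\nu'\}$, the number $\langle\gamma w,w'\rangle-\langle w,w'\rangle$ is divisible by $l$ and has bounded Galois conjugate. So it is either zero or very large. If it is zero and $w=w'$, then $\gamma w=w$, because the conjugate form is definite. Hence two distinct translates of the hyperplanes $\nu^\perp,\nu'^\perp$ are either very far apart or cross at the angle $\alpha$, and distinct crossings are very far apart.

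Cut the hyperplanes along the crossings, and reglue each half to the half of the other hyperplane with which it makes the angle $\pi-\alpha$. We get a closed two-sided immersed hypersurface in $\matH^n/\Gamma$. Choose a component which contains a crossing and round its corners, so that its principal curvatures are $O(\alpha)$. Its fundamental group is convex cocompact. Its limit set is not a round sphere, since it contains the ideal boundaries of two faces spanning different hyperplanes.

Geometrically finite subgroups of $\Gamma$ are separable~\cite{BHW}. So the hypersurface lifts to a finite covering in which it is embedded with a collar of width $\tau$ on each side, and we cut along it.
\finedimo

By Corollary~\ref{equiv:cor}, for small $\varepsilon$ the doubles of these manifolds are not homotopy equivalent to hyperbolic manifolds, and their limit sets are not quasisymmetric to any Schottky set of measure zero in $S^{n-1}$.

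\paragraph{Counterexamples in dimension three}
Let $M$ be a compact hyperbolic $3$-manifold with non-empty totally geodesic boundary and a collar of width $2\tau$. By Ahlfors--Bers theory its holonomy has arbitrarily small non-trivial deformations. For every $\varepsilon>0$ these give $(\varepsilon,\tau)$-manifolds which are homeomorphic to $M$ and have a different holonomy. So Theorems~\ref{main:teo} and~\ref{glue:teo} are false for $n=3$. This agrees with the vanishing of the coefficient $n-3$ in the proof of Lemma~\ref{bdry:lem}.

\end{document}
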